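\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{cite}
\usepackage{mathptmx}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dz}{\,\mathrm{d}z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\DeclareMathAlphabet{\mathcal}{OMS}{cmsy}{m}{n}

\begin{document}
\allowdisplaybreaks

\title{A Sharp Determinant Criterion for the Selection of Measure-Valued Solutions of the Isentropic Euler System}
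\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A measure-valued solution enters the isentropic Euler equations and the energy inequality only through its mean density $\rho$, mean momentum $m$, Reynolds stress $R$ and mean pressure $P$. We determine exactly which such quadruples are limits of weak solutions, in every dimension $d\geq2$ and for every adiabatic exponent $\gamma>1$, with vacuum and concentrations allowed. The answer is explicit: the pressure has no singular part, and $\det(I+R^{\ac}/P)^{\gamma-1}\geq P/\rho^\gamma$. Every vanishing viscosity limit satisfies this criterion, with no assumption beyond the energy inequality. Conversely, if the criterion holds and the energy does not increase, then the approximating weak solutions can be chosen with strongly convergent initial data and with the local energy inequality; for $\gamma>1+2/d$ this last statement is proved for densities that are strongly continuous in time. As an application, we show that the mean density and momentum of every admissible measure-valued solution are limits of admissible weak solutions if and only if $\gamma\leq1+2/d$.
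\end{abstract}

\section{Introduction}

The motion of an inviscid gas at constant entropy is governed by the system
\begin{align}
\begin{split}
\partial_t\rho+\dv(\rho u)&=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla_x\rho^\gamma&=0
\end{split}\label{eq:euler}
\end{align}
for the density $\rho\geq0$ and the velocity $u$. Here $\gamma>1$, and the space dimension is $d\geq2$. Weak solutions of \eqref{eq:euler} are not unique, even under an entropy condition~\cite{DS10,CDK}, and energy bounds do not make sequences of approximate solutions compact. The limits of such sequences are described by measure-valued solutions~\cite{DM87,Neu93,GSW15}.

The equations involve only four averages of a measure-valued solution: the density $\rho$, the momentum $m$, the convective flux, which we write as $m\otimes m/\rho+R$, and the pressure $P$. They read
\begin{align}
\partial_t\rho+\dv m=0,\qquad \partial_tm+\dv\left(\frac{m\otimes m}{\rho}+R\right)+\nabla_xP=0.\label{eq:moments}
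\end{align}
The definition imposes no pointwise restriction other than $R\geq0$ and $P\geq\rho^\gamma$. In this form measure-valued solutions are known as dissipative solutions, cf.~\cite{BFH,ELW}. Nothing in the definition says that they come from actual flows, and a solution that does not may be discarded. The following is known about this selection problem.
\begin{itemize}
\item For the incompressible Euler equations nothing is discarded: weak solutions generate every measure-valued solution~\cite{SW12}.
\item For \eqref{eq:euler} this fails~\cite{CFKW}. Gallenm\"uller and Wiedemann~\cite{GW21} found examples with Lipschitz initial data that are generated neither by weak solutions nor by vanishing viscosity. Their criterion applies to mixtures of two states that are not wave-cone-connected and carry no concentration.
\item For $\gamma=1+2/d$ and bounded solutions away from vacuum, the same authors~\cite{GW23} gave sufficient conditions for generation by weak solutions. These are Jensen inequalities for truncated quasiconvex envelopes. They do not coincide with the known necessary conditions, and they do not yield the local energy inequality.
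\item Chen, Vasseur and Yu~\cite{CVY} converted Reynolds stresses into oscillations of the velocity and obtained a dense set of wild initial data for $\gamma\leq1+2/d$. Boutros and Markfelder~\cite{BM} obtained a dense set of wild data under the local energy inequality.
\end{itemize}

In this paper we solve the selection problem for the four averages. The answer is the condition
\begin{align}
P\in L^1\qquad\text{and}\qquad P^{1+d(\gamma-1)}\leq\rho^\gamma\det\left(PI+R^{\ac}\right)^{\gamma-1}\quad\text{a.e.},\label{eq:D}\tag{D}
\end{align}
where $R^{\ac}$ is the density of the absolutely continuous part of the measure $R$. Our main result, Theorem~\ref{Thm:main}, states that a dissipative solution is a limit of weak solutions if and only if it satisfies \eqref{eq:D}, and that every vanishing viscosity limit satisfies \eqref{eq:D}. We assume no uniform bound, no lower bound on the density and no equi-integrability. The theorem also provides approximations that satisfy the local energy inequality.

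Condition \eqref{eq:D} says that an excess of pressure has to be confined by Reynolds stress. For instance, the kinetic energy lost in a vanishing viscosity limit to oscillations and concentrations is at least half of the internal energy lost in this way (Lemma~\ref{Lem:trace}). The criterion can also discard the mean fields $(\rho,m)$ themselves, whatever measure is attached to them. Theorem~\ref{Thm:threshold} shows that this happens precisely when $\gamma>1+2/d$.

Let us state the limits of these results. We characterize the four averages, not the whole Young measure. For vanishing viscosity sequences we prove that \eqref{eq:D} is necessary, but not that it is sufficient. Finally, for $\gamma>1+2/d$ our approximations are shown to be energy admissible only if $\rho$ is strongly continuous in time.

The necessity of \eqref{eq:D} rests on Serre's determinant inequality for positive divergence-free tensors, and on his idea of testing with solutions of the Monge--Amp\`ere equation~\cite{Serre}. As Serre points out, the Navier--Stokes tensor is not positive. The semicontinuity theorems derived from his inequality~\cite{DST,SkW,DT} require higher integrability or control of the divergence as a measure, and a vanishing viscosity sequence has neither. We therefore modify the Monge--Amp\`ere solution so that its spatial Hessian is bounded. It then tolerates any stress error that is small in $L^1$. In particular, the pressure of a vanishing viscosity sequence cannot concentrate. For fixed viscosity, an improved pressure estimate was recently obtained by Hong, Peng and Zhu~\cite{HPZ}.

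For sufficiency we use boxes of gas in near vacuum, held together by beams of Reynolds stress. They are the equality case of the Loomis--Whitney inequality, which is the diagonal case of Serre's inequality. The remaining stress is removed by convex integration in the tradition of De Lellis and Sz\'ekelyhidi~\cite{DS10}. As in~\cite{Isett,DK}, third moments of the oscillations supply the energy flux.

Section~\ref{Sect:prelim} contains the definitions. In Section~\ref{Sect:nec} we prove the determinant inequality for sequences with small stress errors, and in Section~\ref{Sect:suff} we construct the oscillations. Section~\ref{Sect:appl} contains the main theorem and its applications.

\section{Preliminaries}\label{Sect:prelim}

We write $z=(t,x)\in\R^{1+d}$. The operators $\nabla$, $D^2$ and $\Dv$ act on $z$, while $\nabla_x$, $D_x^2$, $\dv$ and $\Delta$ act on $x$. Let $\T^d=\R^d/\Z^d$ and $Q_T=[0,T]\times\T^d$ with $T<\infty$. We set
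\begin{align*}
N:=1+d(\gamma-1),\qquad c:=\frac1{\gamma-1}-\frac d2,\qquad E(\rho,m):=\frac{|m|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}.
\end{align*}
Thus $\gamma\leq1+2/d$ is equivalent to $c\geq0$, and to $N\leq3$. Momenta are always required to vanish where the density does, and quotients are set to zero there.

Initial data $(\rho_0,m_0)$ are assumed to have finite energy $E_0:=\int_{\T^d}E(\rho_0,m_0)\dx$. A sequence of data \emph{converges strongly} if $\rho_{0,n}\to\rho_0$ in $L^\gamma$ and $m_{0,n}/\sqrt{\rho_{0,n}}\to m_0/\sqrt{\rho_0}$ in $L^2$.

\begin{defi}
Let $\rho\geq0$ and $m$ be functions on $(0,T)\times\T^d$, let $R$ be a positive semi-definite matrix-valued measure, and let $P\geq\rho^\gamma$ be a scalar measure. The quadruple $(\rho,m,R,P)$ is a \emph{dissipative solution} with data $(\rho_0,m_0)$ if the following two conditions hold.
\begin{itemize}
\item The equations \eqref{eq:moments}, with the initial data, hold when tested with functions in $C_c^\infty([0,T)\times\T^d)$.
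\item The time marginal of the measure $\frac{|m|^2}{2\rho}+\frac12\tr R+\frac1{\gamma-1}P$ has a density $\mathcal E\in L^\infty(0,T)$, called the \emph{total energy}.
\end{itemize}
The solution is \emph{admissible} if $\mathcal E\leq E_0$ a.e. It is a \emph{weak solution} if $R=0$ and $P=\rho^\gamma$. A weak solution is an \emph{entropy solution} if $(E+\rho^\gamma)m/\rho$ is integrable and
\begin{align*}
\partial_tE(\rho,m)+\dv\left((E(\rho,m)+\rho^\gamma)\frac m\rho\right)\leq0
\end{align*}
holds with initial value $E(\rho_0,m_0)$, when tested with non-negative functions in $C_c^\infty([0,T)\times\T^d)$.
\end{defi}

It follows from the equations that $\rho$ and $m$ are weakly continuous in time and attain the data.

\begin{rem}
A generalized measure-valued solution $(\nu,\sigma,\nu^\infty)$ in the sense of~\cite{GSW15,GW21} describes oscillations and concentrations of $(\rho,\sqrt\rho u)$. It defines $\rho=\langle\nu,\xi_1\rangle$, $m=\langle\nu,\sqrt{\xi_1}\xi'\rangle$ and
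\begin{align*}
\frac{m\otimes m}\rho+R=\langle\nu,\xi'\otimes\xi'\rangle+\langle\nu^\infty,\beta'\otimes\beta'\rangle\sigma,\qquad P=\langle\nu,\xi_1^\gamma\rangle+\langle\nu^\infty,\beta_1^\gamma\rangle\sigma.
\end{align*}
If its energy is bounded, this is a dissipative solution. Every dissipative solution arises in this way: let $\nu$ be a Dirac measure and put $R$ and $P-\rho^\gamma$ into the concentration part.
\end{rem}

\begin{defi}
A \emph{vanishing viscosity sequence} consists of distributional solutions $(\rho_n,u_n)$ of
\begin{align*}
\partial_t\rho_n+\dv(\rho_nu_n)=0,\qquad\partial_t(\rho_nu_n)+\dv(\rho_nu_n\otimes u_n)+\nabla_x\rho_n^\gamma=\mu_n\dv\mathbb S(\nabla_xu_n)
\end{align*}
with $\mu_n\to0$ and bounded initial energies $E_{0,n}$, such that for a.e.\ $t$
\begin{align*}
\int E(\rho_n,\rho_nu_n)(t)\dx+\mu_n\int_0^t\!\!\int\mathbb S(\nabla_xu_n):\nabla_xu_n\dx\dd s\leq E_{0,n}.
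\end{align*}
Here $\mathbb S(\nabla_xu)=\eta(\nabla_xu+\nabla_xu^T)+\lambda(\dv u)I$ with $\eta>0$ and $\lambda\geq-2\eta/d$.

A sequence $(\rho_n,m_n)$, $m_n=\rho_nu_n$, \emph{generates} $(\rho,m,R,P)$ if, in the sense of distributions,
\begin{align*}
\rho_n\to\rho,\qquad m_n\to m,\qquad\frac{m_n\otimes m_n}{\rho_n}\to\frac{m\otimes m}\rho+R,\qquad\rho_n^\gamma\to P.
\end{align*}
\end{defi}

Splitting $\mathbb S$ into its trace and its traceless part gives $|\mathbb S|^2\leq C\,\mathbb S:\nabla_xu$. Hence every vanishing viscosity sequence satisfies
\begin{align}
\|\mu_n\mathbb S(\nabla_xu_n)\|_{L^2_{t,x}}\leq C\sqrt{\mu_n}.\label{eq:visc}
\end{align}

We write symmetric matrices of size $1+d$ in block form, and for $\rho>0$ we set
\begin{align*}
A=\begin{pmatrix}\rho&m^T\\m&S\end{pmatrix},\qquad\Sigma(A):=S-\frac{m\otimes m}\rho,\qquad\text{so that}\quad\det A=\rho\det\Sigma(A).
\end{align*}
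With $S=m\otimes m/\rho+R+PI$, the system \eqref{eq:moments} becomes $\Dv A=0$, and the energy density is $\frac12\tr S+cP$. The map $A\mapsto\Sigma(A)-\rho^\gamma I$ is concave. Therefore
\begin{align*}
\mathcal U:=\{A:\ \rho>0,\ \Sigma(A)>\rho^\gamma I\}
\end{align*}
is open and convex. On $\mathcal U$ we define
\begin{align*}
G(A):=\left(\rho^\gamma\det\Sigma(A)^{\gamma-1}\right)^{1/N}=(\rho^\gamma)^{1/N}\left(\det\Sigma(A)^{1/d}\right)^{1-1/N}\geq\rho^\gamma.
\end{align*}

We record a linear consequence of the criterion.

\begin{lem}\label{Lem:trace}
If \eqref{eq:D} holds, then $\tr R\geq(P-\rho^\gamma)/(\gamma-1)$ as measures.
\end{lem}
\begin{proof}
Where $\rho=0$, condition \eqref{eq:D} gives $P=0$. Elsewhere
\begin{align*}
\frac{\tr R^{\ac}}P\geq\log\det\left(I+\frac{R^{\ac}}P\right)\geq\frac1{\gamma-1}\log\frac P{\rho^\gamma}\geq\frac1{\gamma-1}\left(1-\frac{\rho^\gamma}P\right).
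\end{align*}
The singular part of $\tr R$ is non-negative.
\end{proof}

\section{A Determinant Inequality for Sequences with Small Stress Errors}\label{Sect:nec}

This section is local. On an open subset of $\R^{1+d}$ we consider distributional solutions of
\begin{align}
\partial_t\rho+\dv(\rho u)=0,\qquad\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla_x\rho^\gamma=\dv\mathcal S,\label{eq:approx}
\end{align}
where $\mathcal S$ is a locally integrable matrix field of arbitrary sign. The tensor
\begin{align}
A=\rho\,(1,u)\otimes(1,u)+\diag(0,\rho^\gamma I)\label{eq:tensor}
\end{align}
is positive semi-definite. It satisfies $\det A=\rho^{1+d\gamma}$ and $\Dv(A-\diag(0,\mathcal S))=0$.

Let $M$ be a symmetric positive definite matrix of size $1+d$, and let $K>|M|$, where $|M|$ is the operator norm. We denote by $\mathcal C(M,K)$ the set of $\Z^{1+d}$-periodic functions $\varphi$ with $\varphi(0)=0$ such that
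\begin{align*}
\theta(z):=\tfrac12z\cdot Mz+\varphi(z)\quad\text{is convex and}\quad D_x^2\theta\leq KI.
\end{align*}
Periodicity and $D^2\varphi\geq-M$ imply $\|\nabla\varphi\|_\infty\leq C|M|$. So every sequence in $\mathcal C(M,K)$ has a subsequence that converges uniformly to some $\varphi\in\mathcal C(M,K)$. By convexity the gradients converge a.e. The inequality $\|\nabla_xh\|_\infty^2\leq C\|h\|_\infty\|D_x^2h\|_\infty$, applied to differences, shows that the spatial gradients are continuous on $\R^{1+d}$ and converge uniformly.

We use two classical results. The first is due to Li~\cite{Li}: if $f$ is smooth, positive and $\Z^{1+d}$-periodic with mean $\det M$, then there is a smooth periodic $\varphi_0$ with $M+D^2\varphi_0>0$ and $\det(M+D^2\varphi_0)=f$. The second is Alexandrov's theorem: a convex function has a second order Taylor expansion a.e., and the Hessian in this expansion is the density of the absolutely continuous part of the distributional Hessian.

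The next lemma bounds the spatial Hessian by means of an envelope, in the spirit of the regularization of Lasry and Lions~\cite{LL}. The point is that the Monge--Amp\`ere inequality is lost only where the Hessian is large.

\begin{lem}\label{Lem:cap}
For $f$ as above there is $\varphi\in\mathcal C(M,K)$ such that at almost every point
\begin{align*}
\det D^2\theta\geq f\qquad\text{or}\qquad\tr D_x^2\theta\geq K.
\end{align*}
\end{lem}
\begin{proof}
Let $\theta_0=\frac12z\cdot Mz+\varphi_0$, and define
\begin{align*}
\theta(t,x):=\sup\sum_i\lambda_i\left(\theta_0(t,x+h_i)-\frac K2|h_i|^2\right).
\end{align*}
The supremum is taken over all finite families with $\lambda_i\geq0$, $\sum\lambda_i=1$ and $\sum\lambda_ih_i=0$. Since $K>|M|$, the function $\theta-\frac12z\cdot Mz$ is finite and periodic. Moreover $\theta\geq\theta_0$, and $\theta$ is convex, being a supremum of convex functions. For fixed $t$, the function $\hat g:=\theta(t,\cdot)-\frac K2|\cdot|^2$ is the concave envelope of $g:=\theta_0(t,\cdot)-\frac K2|\cdot|^2$. Hence $D_x^2\theta\leq KI$.

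Let $z=(t,x)$ be a point at which $\theta$ has a second order expansion and $\tr D_x^2\theta<K$. Then the Hessian of $\hat g$ at $x$ is negative definite. So the tangent plane $\ell$ of the concave function $\hat g$ at $x$ touches $\hat g$ only at $x$. The function $\ell-g$ is continuous, non-negative and coercive. Its minimum is zero, for otherwise $\ell$ could be lowered and would still dominate $g$, and hence $\hat g$. At a minimum point we have $g=\hat g=\ell$, so this point is $x$.

Thus the non-negative function $\theta-\theta_0$ vanishes at $z$. It follows that $D^2\theta(z)\geq D^2\theta_0(z)$, and so $\det D^2\theta(z)\geq f(z)$. Subtracting a constant gives $\varphi(0)=0$.
\end{proof}

\begin{lem}\label{Lem:test}
Let \eqref{eq:approx} hold in $\mathcal Q=(0,1)^{1+d}$ with $A,\mathcal S\in L^1(\mathcal Q)$. Let $\chi\in C_c^\infty(\mathcal Q)$ with $0\leq\chi\leq1$, let $f\geq0$ satisfy $\int_{\mathcal Q}f\dz=\det M$, and let $\eps>0$. Then there is $\varphi\in\mathcal C(M,K)$ such that
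\begin{align}
\begin{split}
&\int\chi\min\left\{(d+1)\left(f\rho^{1+d\gamma}\right)^{\frac1{d+1}},K\rho^\gamma\right\}\dz\\
&\qquad\leq\eps+\int\chi A:M\dz-\int A:(\nabla\varphi\otimes\nabla\chi)\dz+C_\chi K\|\mathcal S\|_{L^1(\mathcal Q)}.
\end{split}\label{eq:test}
\end{align}
\end{lem}
\begin{proof}
By dominated convergence we may assume, at the cost of $\eps$, that $f$ is smooth, positive and periodic. Take $\varphi$ from Lemma~\ref{Lem:cap}. For positive semi-definite $H$ we have
\begin{align*}
A:H\geq(d+1)(\det A\det H)^{\frac1{d+1}}.
\end{align*}
We also have $A:H\geq\diag(0,\rho^\gamma I):H$. So $A:D^2\theta$ dominates the minimum in \eqref{eq:test} a.e.

Let $\varphi_\delta$ be a mollification of $\varphi$, and test $\Dv(A-\diag(0,\mathcal S))=0$ with $\chi\nabla\varphi_\delta$. This gives
\begin{align*}
\int\chi A:(M+D^2\varphi_\delta)\dz=\int\chi A:M\dz-\int A:(\nabla\varphi_\delta\otimes\nabla\chi)\dz+\int\mathcal S:\nabla_x(\chi\nabla_x\varphi_\delta)\dz.
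\end{align*}
The last term involves only spatial derivatives of $\varphi_\delta$, and these are bounded by $CK$. Let $\delta\to0$. Fatou's lemma applies on the left, and dominated convergence applies to the middle term on the right.
\end{proof}

\begin{theo}\label{Thm:nec}
Let $(\rho_n,u_n,\mathcal S_n)$ solve \eqref{eq:approx} in an open set $\mathcal O\subset\R^{1+d}$. Assume that the tensors $A_n$ from \eqref{eq:tensor} are bounded in $L^1_{\mathrm{loc}}$ and that $\mathcal S_n\to0$ in $L^1_{\mathrm{loc}}$.
\begin{enumerate}
\item[(a)] For every compact $\mathcal K\subset\mathcal O$ there are a compact $\mathcal K'\subset\mathcal O$ and a constant $C$ such that for all $n$ and all $L>0$
\begin{align*}
\int_{\mathcal K\cap\{\rho_n>L\}}\rho_n^\gamma\dz\leq C\left(L^{-1/d}+\|\mathcal S_n\|_{L^1(\mathcal K')}\right).
\end{align*}
In particular, $(\rho_n^\gamma)$ is locally equi-integrable.
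\item[(b)] Suppose that the sequence generates $(\rho,m,R,P)$ and that $(\rho_n)$ generates the Young measure $\nu$. Then $P=\langle\nu,s^\gamma\rangle\in L^1_{\mathrm{loc}}$, and
\begin{align}
\langle\nu,s^{\gamma+1/d}\r\rangle^d\leq\rho\det\left(PI+R^{\ac}\right)\quad\text{a.e.}\label{eq:serre}
\end{align}
Consequently the inequality in \eqref{eq:D} holds.
\end{enumerate}
\end{theo}
\begin{proof}
\textbf{Step 1: Proof of (a).} The system \eqref{eq:approx} is invariant under translations and dilations of $z$. By a covering argument we may assume $\mathcal K\subset\mathcal Q$ and $\mathcal K'=\overline{\mathcal Q}\subset\mathcal O$. Fix $\chi$ with $\chi=1$ on $\mathcal K$.

Let $Y$ be the integral to be estimated. We may assume $Y>0$ and $\|\mathcal S_n\|_{L^1(\mathcal Q)}<1/2$. Apply Lemma~\ref{Lem:test} with $M=I$ and $f=Y^{-1}\rho_n^\gamma\mathbf 1_{\mathcal K\cap\{\rho_n>L\}}$. On the set $\mathcal K\cap\{\rho_n>L\}$ we have $(f\rho_n^{1+d\gamma})^{1/(d+1)}\geq\rho_n^\gamma(L/Y)^{1/(d+1)}$. Hence, for all $K>1$,
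\begin{align*}
Y\min\left\{(L/Y)^{\frac1{d+1}},K\right\}\leq C\left(1+K\|\mathcal S_n\|_{L^1(\mathcal Q)}\right).
\end{align*}
Choose $K=\|\mathcal S_n\|_{L^1(\mathcal Q)}^{-1}$, or let $K\to\infty$ if $\mathcal S_n=0$. Then $Y\leq CL^{-1/d}$ or $Y\leq C\|\mathcal S_n\|_{L^1(\mathcal Q)}$. This proves (a), and with it the formula for $P$.

\textbf{Step 2: Blow-up.} Fix $L>0$ and put $w_n=\min\{\rho_n^{\gamma+1/d},L\}$. Let $w$ be the weak* limit of $w_n$, and let $A$ be the limit of $A_n$ in the sense of measures. Almost every $z_0$ is a Lebesgue point of $w$ and of $A^{\ac}$ at which the singular part of $A$ has density zero. Fix such a point, and put $\bar A=A^{\ac}(z_0)$ and $\bar w=w(z_0)$. We claim that $\bar w^d\leq\det\bar A$. We may assume $\bar w>0$.

Replace $z$ by $z_0+rz$, and choose a diagonal sequence with $r\to0$ and $n\to\infty$. Keeping the notation, we obtain solutions of \eqref{eq:approx} in $\mathcal Q$ for which $A_n$ is bounded in $L^1(\mathcal Q)$ and
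\begin{align*}
A_n\overset*\rightharpoonup\bar A,\qquad w_n\overset*\rightharpoonup\bar w,\qquad\|\mathcal S_n\|_{L^1(\mathcal Q)}\to0.
\end{align*}

\textbf{Step 3: Proof of the claim.} Fix $M$ with $\det M=1$. Put $f_n=\kappa_nw_n$, where $\kappa_n=(\int_{\mathcal Q}w_n\dz)^{-1}\to1/\bar w$. We have $\rho_n^{1+d\gamma}\geq w_n^d$, and $\rho_n^\gamma\geq c_Lw_n$ with a constant $c_L>0$. So for a large $K$, independent of $n$, the minimum in \eqref{eq:test} is at least $(d+1)\kappa_n^{1/(d+1)}w_n$.

Let $\varphi_n$ be given by Lemma~\ref{Lem:test} with $\eps=1/n$. Pass to a subsequence with $\varphi_n\to\varphi$, and consider the expression $A_n:(\nabla\varphi_n\otimes\nabla\chi)$. In it, $\partial_t\varphi_n$ is multiplied only by $\rho_n$ and $\rho_nu_n$. These are bounded in $L^\gamma$ and $L^{2\gamma/(\gamma+1)}$, and $\partial_t\varphi_n$ converges boundedly a.e. All other terms contain $\nabla_x\varphi_n$, which converges uniformly to a continuous function. We can therefore pass to the limit in \eqref{eq:test}:
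\begin{align*}
(d+1)\bar w^{\frac d{d+1}}\int\chi\dz\leq\int\chi\bar A:M\dz-\int\bar A:(\nabla\varphi\otimes\nabla\chi)\dz=\int\chi\dd\left(\bar A:D^2\theta\right)\leq\bar A:M.
\end{align*}
The last inequality holds because $\bar A:D^2\theta$ is a non-negative periodic measure of mass $\bar A:M$ per cell. Let $\chi\uparrow1$. The infimum of $\bar A:M$ over $\det M=1$ is $(d+1)(\det\bar A)^{1/(d+1)}$, so the claim follows. Letting $L\to\infty$ gives \eqref{eq:serre}.

\textbf{Step 4: Conclusion.} Since $\gamma=\frac1N+(1-\frac1N)(\gamma+\frac1d)$, H\"older's inequality and \eqref{eq:serre} yield
\begin{align*}
P^N=\langle\nu,s^\gamma\rangle^N\leq\langle\nu,s\rangle\,\langle\nu,s^{\gamma+1/d}\rangle^{d(\gamma-1)}\leq\rho^\gamma\det\left(PI+R^{\ac}\right)^{\gamma-1}.&\qedhere
\end{align*}
\end{proof}

\section{Construction of Oscillating Solutions}\label{Sect:suff}

We add an energy flux $q$ to the unknowns and consider the linear system
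\begin{align}
\partial_t\rho+\dv m=0,\qquad\partial_tm+\dv S=0,\qquad\tfrac12\partial_t\tr S+\dv q=0.\label{eq:linear}
\end{align}
The components of a state $Y=(A,q)=(\rho,m,S,q)$ are denoted by $Y_A$, $Y_\rho$, $Y_m$ and $Y_S$. We put $\mathcal V:=\mathcal U\times\R^d$.

A \emph{wave} is a smooth solution of \eqref{eq:linear} of the form
\begin{align*}
Y(t,x)=\hat Y\left(O^T(x-tv)\right),
\end{align*}
where $O$ is orthogonal, $v\in\R^d$, and $\hat Y$ is $\Z^d$-periodic with mean zero. In this section $\langle\cdot\rangle$ denotes the average over a period.

\begin{lem}\label{Lem:cutoff}
Let $Y$ be a wave and $\chi\in C_c^\infty(\R^{1+d})$. There are smooth solutions $Y_k$ of \eqref{eq:linear}, supported in $\operatorname{supp}\chi$, such that $Y_k-\chi Y(k\,\cdot)\to0$ uniformly as $k\to\infty$. If $Y_\rho=0$, then $(Y_k)_\rho=0$.
\end{lem}
\begin{proof}
For a vector field $g$ let $\mathcal Rg=\Delta^{-1}(\nabla_xg+\nabla_xg^T-(\dv g)I)$, so that $\dv\mathcal Rg=g$. On the level of symbols, define successively
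\begin{align*}
\tilde m&=m-\nabla_x\Delta^{-1}(\partial_t\rho+\dv m),\\
\tilde S&=S-\mathcal R(\partial_t\tilde m+\dv S),\\
\tilde q&=q-\nabla_x\Delta^{-1}\left(\tfrac12\partial_t\tr\tilde S+\dv q\right).
\end{align*}
Then $\mathcal P(\rho,m,S,q):=\Delta^3(\rho,\tilde m,\tilde S,\tilde q)$ is a homogeneous differential operator of order six with constant coefficients. It maps every smooth field to a solution of \eqref{eq:linear}, and on solutions it coincides with $\Delta^3$. Let $W$ be the wave with $\Delta^3W=Y$. By the product rule, $Y_k:=k^{-6}\mathcal P(\chi W(k\,\cdot))$ has the required properties.
\end{proof}

The next lemma patches waves together. To obtain control at every time we stagger the cells, a device taken from~\cite{DS10}.

\begin{lem}\label{Lem:patch}
Let $Z\colon Q_T\to\mathcal V$ be continuous, and let $\Phi_1,\dots,\Phi_r$ be continuous functions on $\{(z,Y):Z(z)+Y\in\mathcal V\}$. Suppose that for every $z\in Q_T$ there is a wave $Y^z$ such that $Z(z)+Y^z(\cdot)$ takes values in $\mathcal V$ and $\langle\Phi_j(z,Y^z)\rangle<0$ for all $j$. Then there is a smooth solution $Y$ of \eqref{eq:linear} on $Q_T$ such that $Z+Y$ takes values in $\mathcal V$ and
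\begin{align*}
\int_{\T^d}\tr Y_S(t,x)\dx=0,\qquad\int_{\T^d}\Phi_j\big((t,x),Y(t,x)\big)\dx<0\qquad\text{for all }t\in[0,T]\text{ and all }j.
\end{align*}
If $Y^z_\rho=0$ for all $z$, then $Y_\rho=0$.
\end{lem}
\begin{proof}
The set $\mathcal V$ is open and convex, and $Q_T$ is compact. So there are $\delta>0$ and a finite open cover of $Q_T$ with one wave $Y^i$ for each member $U_i$, such that for $z\in U_i$ the following holds:
\begin{itemize}
\item the values of $Z(z)+sY^i(\cdot)$, $s\in[0,1]$, have distance at least $\delta$ from the complement of $\mathcal V$;
\item $\langle\Phi_j(z,Y^i)\rangle\leq-\delta$ for all $j$.
\end{itemize}
Let $C_1$ bound all $|\Phi_j(z,Y)|$ for $z\in U_i$ and $Y$ within distance $\delta/2$ of a value of $sY^i$.

Divide $\T^d$ into $\ell^d$ cubes of side $1/\ell$. Cut the column over the $\alpha$-th cube at the times $(\Z+\alpha\ell^{-d})/\ell$. For large $\ell$, the part of each cell that lies in $Q_T$ is contained in some $U_i$, and we assign $Y^i$ to the cell. In each cell choose a cutoff $\chi$ with values in $[0,1]$ that equals one on a slightly smaller box. Different columns are cut at different times. So we can arrange that at each time the slices of the smaller boxes cover $\T^d$ up to a set of measure $2\ell^{-d}$.

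Let $Y$ be the sum, over the cells that meet $Q_T$, of the fields $Y_k$ from Lemma~\ref{Lem:cutoff}. For large $k$, the field $Z+Y$ takes values in $\mathcal V$. Since $Y$ has compact support in $\R\times\T^d$, the third equation in \eqref{eq:linear} gives $\int\tr Y_S\dx=0$. On the smaller boxes we apply the Riemann--Lebesgue lemma in $x$. It holds uniformly in $t$, because time only translates the periodic profile. Hence
\begin{align*}
\limsup_{k\to\infty}\,\sup_t\int_{\T^d}\Phi_j(z,Y(z))\dx\leq-\delta(1-2\ell^{-d})+2C_1\ell^{-d}.
\end{align*}
This is negative for large $\ell$.
\end{proof}

We now come to the waves that realize all pressures allowed by \eqref{eq:D}.

\begin{lem}\label{Lem:box}
Let $A\in\mathcal U$, and let $P$ be a number with $\rho^\gamma\leq P\leq G(A)$ and $PI\leq\Sigma(A)$. For every $\delta>0$ there is a wave $Y$ such that $A+Y_A$ takes values in $\mathcal U$ and $|\langle(\rho+Y_\rho)^\gamma\rangle-P|\leq\delta$.
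\end{lem}
\begin{proof}
Let $u=m/\rho$. Write $\Sigma(A)=\sum_i\sigma_io_i\otimes o_i$, where the $o_i$ are the columns of an orthogonal matrix $O$. Put $f=(\rho^\gamma/P)^{1/(\gamma-1)}\in(0,1]$. The hypotheses say that $P/\sigma_i\leq1$ and $\prod_i(P/\sigma_i)\leq f$. So there are numbers $\ell_i\in[P/\sigma_i,1]$ with $\prod_i\ell_i=f$.

Let $y=O^T(x-tu)$, and let $\chi_i$ be the $1$-periodic extension of $\mathbf 1_{[0,\ell_i)}$, evaluated at $y_i$. Define
\begin{align*}
r=\frac\rho f\prod_j\chi_j,\qquad s_i=\frac Pf\prod_{j\neq i}\chi_j+\sigma_i-\frac P{\ell_i},
\end{align*}
and
\begin{align*}
\hat A=r\,(1,u)\otimes(1,u)+\sum_is_i\,(0,o_i)\otimes(0,o_i).
\end{align*}
The function $r$ is transported by $u$, and $s_i$ does not depend on $y_i$. Hence $\Dv\hat A=0$. Since $(\rho/f)^\gamma=P/f$, we find
\begin{align*}
\langle r\rangle=\rho,\qquad\langle s_i\rangle=\sigma_i,\qquad\langle r^\gamma\rangle=P,\qquad s_i\geq r^\gamma.
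\end{align*}
So $\hat A$ has mean $A$ and takes finitely many values, all in the closure of $\mathcal U$.

For $\kappa\in(0,1)$ the values of $A+(1-\kappa)(\hat A-A)$ lie in $\mathcal U$, and by convexity they stay there after mollification in $y$. Let $Y_A$ be the mollification of $(1-\kappa)(\hat A-A)$, and complete it to a wave by the flux $\frac12(\tr Y_S)u$. It remains to take $\kappa$ and the mollification parameter small.
\end{proof}

Finally, we remove the Reynolds stress while keeping the density and the total energy fixed.

\begin{prop}\label{Prop:ci}
Let $A\colon Q_T\to\mathcal U$ be smooth with $\Dv A=0$, and put $H(t)=\int_{\T^d}(\frac12\tr S+c\rho^\gamma)\dx$. Let $\delta>0$, and let finitely many continuous matrix fields $\zeta_j$ on $Q_T$ be given. Then there is $\tilde m\in C([0,T];L^3(\T^d))$ such that $(\rho,\tilde m)$ is a weak solution with data $(\rho,\tilde m)(0)$ and
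\begin{align}
\partial_tE(\rho,\tilde m)+\dv\left((E(\rho,\tilde m)+\rho^\gamma)\frac{\tilde m}\rho\right)=H'(t),\qquad\int_{\T^d}E(\rho,\tilde m)(t)\dx=H(t).\label{eq:localenergy}
\end{align}
Moreover, its tensor $\tilde A$ from \eqref{eq:tensor} satisfies $|\int_{\T^d}\zeta_j:(\tilde A-A)\dx|\leq\delta$ for all $t$ and $j$.
\end{prop}
\begin{proof}
For a state $Z=(\rho,m,S,q)\in\mathcal V$ we put $u=m/\rho$ and
\begin{align*}
R&=\Sigma(A)-\rho^\gamma I>0,&e&=\tfrac12\tr S+c\rho^\gamma=E(\rho,m)+\tfrac12\tr R,\\
F&=q-(e+\rho^\gamma)u-Ru,&J&=(\tr R)^{3/2}+|F|>0.
\end{align*}
A state is determined by $(\rho,u,R,F)$.

\textbf{Step 1: Shear waves.} Fix $Z\in\mathcal V$. Let $b$ and $\omega$ be orthogonal unit vectors. Let $a$ be a smooth $1$-periodic function of $\omega\cdot(x-tu)$ with $\langle a\rangle=0$. Consider the oscillating state $Z^*$ with density $\rho$ and
\begin{align*}
u^*=u+ab,\qquad R^*=R-\rho\langle a^2\rangle b\otimes b,\qquad F^*=F-\tfrac12\rho\langle a^3\rangle b-a\,(\omega\cdot Rb)\,\omega.
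\end{align*}
We check that $Y:=Z^*-Z$ is a wave. We have
\begin{align*}
Y_m=\rho ab,\qquad Y_S=\rho a(u\otimes b+b\otimes u)+\rho(a^2-\langle a^2\rangle)b\otimes b.
\end{align*}
These have mean zero and satisfy $\omega\cdot Y_m=0$ and $Y_S\omega=(u\cdot\omega)Y_m$. This gives the first two equations in \eqref{eq:linear}. The third holds because
\begin{align*}
\omega\cdot q^*-(u\cdot\omega)e^*=\omega\cdot F+\omega\cdot(R^*+\rho^\gamma I)u
\end{align*}
is constant. Finally, $\langle e^*u^*\rangle=eu+\rho\langle a^2\rangle(u\cdot b)b+\frac12\rho\langle a^3\rangle b$, which gives $\langle q^*\rangle=q$.

We claim that $a$, $b$ and $\omega$ can be chosen such that
\begin{align}
R^*>0,\qquad\langle J(Z^*)\rangle\leq\left(1-\frac1{4d}\right)J(Z),\qquad\langle|Y_m|^3\rangle<C_0J(Z),\label{eq:gain}
\end{align}
where $C_0$ depends only on an upper bound for $\rho$.

Suppose first that $(\tr R)^{3/2}\geq|F|$. Let $b$ be an eigenvector for the largest eigenvalue $\lambda_{\max}$ of $R$, and let $a$ be a sine with $\rho\langle a^2\rangle=\lambda_{\max}/2$. Then $F^*=F$ and $\tr R^*\leq(1-\frac1{2d})\tr R$. Also $|a|^2\leq\tr R/\rho$, and \eqref{eq:gain} follows.

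Suppose now that $(\tr R)^{3/2}<|F|$, and let $b=F/|F|$. Let $a$ be a narrow non-negative bump minus its mean, normalized by $\frac12\rho\langle a^3\rangle=|F|$. As the width tends to zero, $\langle a^2\rangle\to0$ and $\langle|a|^3\rangle/\langle a^3\rangle\to1$. Hence $R^*\to R$ and $\langle|F^*|\rangle\to0$. So $\langle J(Z^*)\rangle\to(\tr R)^{3/2}<J(Z)/2$, and \eqref{eq:gain} holds for a small width.

\textbf{Step 2: Iteration.} Start from $Z_0=(A,q_0)$ with $q_0=\nabla_x\Delta^{-1}(H'-\partial_te)$, so that $\partial_te+\dv q_0=H'$. Given $Z_k$, apply Lemma~\ref{Lem:patch} with the waves from Step~1 and the functions
\begin{align*}
J(Z_k+Y)-\left(1-\frac1{8d}\right)J(Z_k),\qquad|Y_m|^3-C_0J(Z_k),\qquad\pm\zeta_j:Y_A-2^{-k-1}\delta.
\end{align*}
Put $Z_{k+1}=Z_k+Y$. The density does not change, and for all $k$
\begin{align*}
\Dv A_k=0,\qquad\partial_te_k+\dv q_k=H',\qquad\int_{\T^d}e_k\dx=H.
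\end{align*}
Moreover, $\sup_t\int J(Z_k)\dx$ decays geometrically, and so does $\sup_t\|m_{k+1}-m_k\|_{L^3}$. Thus, uniformly in $t$, we have $m_k\to\tilde m$ in $L^3$, $R_k\to0$ in $L^{3/2}$ and $F_k\to0$ in $L^1$. Since $\rho$ is bounded above and below, it follows that, uniformly in $t$ and in $L^1(\T^d)$,
\begin{align*}
A_k\to\tilde A,\qquad e_k\to E(\rho,\tilde m),\qquad q_k\to(E(\rho,\tilde m)+\rho^\gamma)\tilde m/\rho.
\end{align*}
All assertions follow by passing to the limit.
\end{proof}

\section{Application to the Selection of Measure-Valued Solutions}\label{Sect:appl}

We can now state and prove the main result.

\begin{theo}\label{Thm:main}
Let $d\geq2$ and $\gamma>1$, and let $(\rho,m,R,P)$ be a dissipative solution on $(0,T)\times\T^d$ with data $(\rho_0,m_0)$.
\begin{enumerate}
\item[(a)] If it is generated by a vanishing viscosity sequence, then \eqref{eq:D} holds.
\item[(b)] It is generated by a sequence of weak solutions with uniformly bounded energy if and only if \eqref{eq:D} holds.
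\item[(c)] Suppose that it is admissible and satisfies \eqref{eq:D}, and that $\gamma\leq1+2/d$ or $\rho\in C([0,T];L^\gamma(\T^d))$. Then it is generated by admissible weak solutions whose data converge strongly to $(\rho_0,m_0)$. If $\mathcal E$ is non-increasing, these can be chosen to be entropy solutions.
\end{enumerate}
The weak solutions constructed in (b) and (c) have smooth positive density and momentum in $C([0,T];L^3(\T^d))$.
\end{theo}
\begin{proof}
Part (a) and the necessity in (b) follow from Theorem~\ref{Thm:nec} and \eqref{eq:visc}, after passing to a subsequence that generates a Young measure. Assume from now on that \eqref{eq:D} holds.

\textbf{Step 1: Extension in time.} For $\alpha\in(0,1)$ put $\beta=\alpha^{2/(\gamma-1)}$. The quadruple
\begin{align*}
(\beta\rho,\ \alpha\beta m,\ \alpha^2\beta R,\ \alpha^2\beta P)(\alpha t,x)
\end{align*}
is a dissipative solution on $(0,T/\alpha)$ and inherits all hypotheses. As $\alpha\to1$ it converges to the given solution, and its data converge strongly. The topologies involved are metrizable on sets of bounded energy. By a diagonal argument we may therefore assume that the solution is defined up to some time $T'>T$.

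\textbf{Step 2: Mollification.} Let $A$ be the tensor of the solution, with $S=m\otimes m/\rho+R+PI$. A superscript $\eps$ denotes the average over $z+((0,\eps)\times B_\eps)$ against a smooth, rescaled probability kernel. For small $\eps$ it is defined on $Q_T$. Put
\begin{align*}
A_\eps=A^\eps+\diag(\delta,\eps I),\qquad\rho_\eps=\rho^\eps+\delta,
\end{align*}
where $\delta\in(0,\eps)$ is so small that $\rho_\eps^\gamma<(\rho^\eps)^\gamma+\eps$. Then $\Dv A_\eps=0$. The inequalities of Cauchy--Schwarz and Jensen give
\begin{align}
\Sigma(A_\eps)\geq(PI+R^{\ac})^\eps+\eps I\geq(P^\eps+\eps)I>\rho_\eps^\gamma I.\label{eq:sigma}
\end{align}
So $A_\eps$ takes values in $\mathcal U$. The continuous function $P_\eps:=\min\{P^\eps+\eps,G(A_\eps)\}$ satisfies the hypotheses of Lemma~\ref{Lem:box} at every point.

The set defined by \eqref{eq:D} is not convex, so we have to estimate
\begin{align*}
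g_\eps(t):=\int_{\T^d}(P^\eps+\eps-P_\eps)\dx\geq0.
\end{align*}
Let $h=\det\Sigma(A_\eps)^{1/d}$. Since $h\leq\frac1d\tr S_\eps$, it is bounded in $L^1(\T^d)$ uniformly in $t$ and $\eps$. We use \eqref{eq:D}, H\"older's inequality, the concavity of $\det^{1/d}$ on positive semi-definite matrices, and \eqref{eq:sigma}. They give
\begin{align*}
P^\eps\leq\left((\rho^\gamma)^\eps\right)^{1/N}h^{1-1/N},\qquad\text{whereas}\qquad G(A_\eps)=(\rho_\eps^\gamma)^{1/N}h^{1-1/N}.
\end{align*}
Another application of H\"older's inequality yields
\begin{align*}
g_\eps(t)\leq\eps+C\left\|(\rho^\gamma)^\eps(t)-\rho_\eps^\gamma(t)\right\|_{L^1(\T^d)}^{1/N}.
\end{align*}
Hence $g_\eps$ is uniformly bounded and tends to zero in $L^1(0,T)$. If $\rho$ is continuous in time with values in $L^\gamma$, then $g_\eps\to0$ uniformly. In any case $P_\eps\to P$ in $L^1(Q_T)$.

\textbf{Step 3: Oscillations of the density.} Take a sequence $\eps=\eps_n\to0$, and let $(\zeta_j)$ be a dense sequence of continuous matrix fields on $Q_T$. Let $(\psi_j)$ be dense in $C(Q_T)$, with $\psi_1=1$. Apply Lemma~\ref{Lem:patch} to $Z=(A_\eps,0)$, with the waves from Lemma~\ref{Lem:box} and the functions
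\begin{align*}
\pm\zeta_j:Y_A-\eps,\qquad\pm\psi_j\left((\rho_\eps+Y_\rho)^\gamma-P_\eps\right)-\eps,\qquad j\leq n.
\end{align*}
We obtain smooth divergence-free tensors $A_n=A_\eps+Y_A$ with values in $\mathcal U$, such that $\int\tr S_n\dx=\int\tr S_\eps\dx$. They are bounded in $L^\infty(0,T;L^1)$, and $A_n\to A$ and $\rho_n^\gamma\to P$ in the sense of distributions. Their total energy is
\begin{align}
H_n(t)=\int_{\T^d}\left(\tfrac12\tr S_n+c\rho_n^\gamma\right)\dx=\mathcal E^\eps(t)-c\,g_\eps(t)+O(\eps),\label{eq:Hn}
\end{align}
uniformly in $t$. Now apply Proposition~\ref{Prop:ci} to $A_n$, with $\zeta_1,\dots,\zeta_n$ and $\delta=\eps$. The resulting weak solutions have bounded energy and generate $(\rho,m,R,P)$. This proves (b).

\textbf{Step 4: Admissibility.} Under the hypotheses of (c), either $c\geq0$ or $g_\eps\to0$ uniformly. So \eqref{eq:Hn} gives $H_n\leq\mathcal E^\eps+\delta_n$ with constants $\delta_n\to0$. Let $\vartheta\colon[0,\infty)\to[0,1]$ be smooth and non-increasing, with $\vartheta(0)=1$ and $\vartheta=0$ on $[1,\infty)$. Put
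\begin{align*}
H_n^*(t)=\delta_n+\mathcal E^\eps(t)+\vartheta(t/\eps)\left(E_0-\mathcal E^\eps(t)\right).
\end{align*}
Since $\mathcal E^\eps\leq E_0$, we have $H_n\leq H_n^*\leq H_n^*(0)=E_0+\delta_n$. If $\mathcal E$ is non-increasing, then so is $H_n^*$. Moreover $H_n^*-H_n\to0$ in $L^1(0,T)$.

Before applying Proposition~\ref{Prop:ci}, add $\frac2d(H_n^*-H_n)(t)I$ to $S_n$. This preserves the equations, the inclusion in $\mathcal U$ and the limit, and it changes the total energy to $H_n^*$. By \eqref{eq:localenergy} the resulting weak solutions are admissible. They are entropy solutions if $\mathcal E$ is non-increasing.

It remains to consider their data $(\rho_{0,n},m_{0,n})$. The estimates against the $\zeta_j$ hold at $t=0$, and $(\rho,m)$ is weakly continuous in time. So the data converge weakly to $(\rho_0,m_0)$, and their energies converge to $E_0$. The kinetic and the internal energy are both weakly lower semicontinuous, so each of them converges. By uniform convexity, $\rho_{0,n}\to\rho_0$ in $L^\gamma$. Any weak limit point $v$ of $m_{0,n}/\sqrt{\rho_{0,n}}$ in $L^2$ satisfies $\sqrt{\rho_0}v=m_0$ and $\|v\|_{L^2}\leq\|m_0/\sqrt{\rho_0}\|_{L^2}$. Hence $v=m_0/\sqrt{\rho_0}$, and the convergence is strong because the norms converge.
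\end{proof}

In the language of Young measures we obtain the following selection criterion. It requires no structure of the measure and allows concentrations.

\begin{cor}\label{Cor:selection}
Let the generalized measure-valued solution $(\nu,\sigma,\nu^\infty)$ be generated by a vanishing viscosity sequence, or by weak solutions with bounded energy. Then $\langle\nu^\infty,\beta_1^\gamma\rangle\sigma=0$ in $(0,T)\times\T^d$, and
\begin{align*}
\langle\nu,\xi_1^{\gamma+1/d}\rangle^d\leq\rho\det(PI+R^{\ac})\quad\text{a.e.}
\end{align*}
If $R=0$, then the densities converge strongly in $L^\gamma$ and $(\rho,m)$ solves \eqref{eq:euler}.
\end{cor}
\begin{proof}
The first two statements are contained in Theorem~\ref{Thm:nec}. If $R=0$, then $P=\rho^\gamma$ by Lemma~\ref{Lem:trace}. So the $L^\gamma$ norms of the densities converge, and uniform convexity applies.
\end{proof}

Since Theorem~\ref{Thm:nec} is local, the same conclusions hold locally in the interior of any domain.

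\begin{rem}
Here is a natural family of solutions that the criterion discards. Let $(\rho,u,P)$ be a bounded weak solution of the complete Euler system for an ideal gas with exponent $\gamma$. Suppose that $P=\rho^\gamma$ initially and that the entropy increases across shocks, so that $P\geq\rho^\gamma$, with strict inequality on a set of positive measure. Then $(\rho,\rho u,0,P)$ solves \eqref{eq:moments} and conserves energy. It violates \eqref{eq:D} wherever the gas has been heated. So no measure-valued solution with these averages is a vanishing viscosity limit of the isentropic equations. An example with Lipschitz data is the compression wave used in~\cite{CDK,GW21}, continued after its collapse by the Riemann solution of the complete system.
\end{rem}

A measure-valued solution may be discarded while its mean fields $(\rho,m)$ are still attained by another one. We finish by deciding when this is always so. Part (a) below is close to the constructions in~\cite{CVY,BM}; part (b) shows that the range of exponents in it is optimal.

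\begin{theo}\label{Thm:threshold}
Let $d\geq2$.
\begin{enumerate}
\item[(a)] If $\gamma\leq1+2/d$, then the mean fields $(\rho,m)$ of every admissible dissipative solution are the weak limit of entropy solutions whose data converge strongly to $(\rho_0,m_0)$.
\item[(b)] If $\gamma>1+2/d$, then there are $T>0$, Lipschitz data $(\rho_0,m_0)$ and a dissipative solution with $\mathcal E\equiv E_0$ that has the following property. Its mean fields $(\rho,m)$ are not the weak limit of any vanishing viscosity sequence, or of any sequence of admissible weak solutions, whose data converge strongly to $(\rho_0,m_0)$.
\end{enumerate}
\end{theo}
\begin{proof}
(a) Replace $(R,P)$ by $(R+(P-\rho^\gamma)I,\rho^\gamma)$. This preserves \eqref{eq:moments} and lowers the energy density by $c(P-\rho^\gamma)\geq0$. Add a non-negative multiple of $I$, depending only on $t$, to the new Reynolds stress so that the total energy equals $E_0$. Condition \eqref{eq:D} holds trivially, and Theorem~\ref{Thm:main}(c) applies.

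(b) \textbf{Step 1: A solution that has lost energy.} Take a planar simple wave of the first family with small amplitude. Its characteristic speed solves Burgers' equation. Let the initial profile of this speed be periodic and piecewise linear, with one decreasing piece, one increasing piece and two plateaus. When the decreasing piece collapses to a jump, insert the Lax solution of the Riemann problem, which contains a shock; cf.~\cite{Daf}.

For a short further time this defines a bounded weak solution $(\rho^0,m^0)$ without vacuum and with Lipschitz data. Its total energy $\mathcal E^0$ is continuous and non-increasing, and it decreases strictly after the collapse. After a Galilean transformation and a translation, there are $t_0<t_1$ and $r\in(0,1/4)$ such that
\begin{align*}
\Gamma:=E_0-\mathcal E^0(t_0)>0,\qquad(\rho^0,m^0)=(\rho_*,0)\quad\text{on }[t_0,t_1]\times\overline{B_r},
\end{align*}
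where $\rho_*>0$ is constant.

\textbf{Step 2: A local excess of pressure.} For $\alpha>0$ and small $\tau>0$ let $T=t_0+\tau$, and put
\begin{align*}
\psi=\alpha\tau^2s_+^4,\qquad s=\frac{t-t_0}\tau-\frac{|x|^2}{r^2}.
\end{align*}
For $t\leq T$ this function is supported in $[t_0,T]\times\overline{B_r}$. In that cylinder define
\begin{align*}
\rho=\rho_*+\Delta\psi,\quad m=-\nabla_x\partial_t\psi,\quad R=\frac{|m|^2I-m\otimes m}\rho,\quad P=\rho_*^\gamma+\partial_t^2\psi-\frac{|m|^2}\rho.
\end{align*}
Elsewhere let $(\rho,m,R,P)=(\rho^0,m^0,0,(\rho^0)^\gamma)$. In the cylinder the total stress is $(\rho_*^\gamma+\partial_t^2\psi)I$, so \eqref{eq:moments} holds. We have $\partial_t^2\psi=12\alpha s_+^2$ and $|\Delta\psi|+|m|^2\leq C_\alpha\tau^2s_+^2$. Hence $P\geq\rho^\gamma$ for small $\tau$.

Let $B(t)=\int\partial_t^2\psi\dx$. This function is continuous and non-decreasing. The value $B(T)$ is proportional to $\alpha$ and independent of $\tau$. Since $N>3$, we have $\frac1{\gamma-1}=\frac d{N-1}<\frac{3d}{2N}$. So we can fix $\alpha$ such that
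\begin{align}
\frac{B(T)}{\gamma-1}<\Gamma<\frac{3d}{2N}B(T).\label{eq:window}
\end{align}
On $[t_0,T]$ the total energy is $\mathcal E=\mathcal E^0+B/(\gamma-1)+O(\tau^2)$. So the solution is admissible for small $\tau$. Adding $(\gamma-1)(E_0-\mathcal E(t))$ to the pressure gives a dissipative solution with the same mean fields and constant energy. Below, $P$ denotes the pressure before this addition.

\textbf{Step 3: The mean fields are not attained.} Suppose that they are. Then a subsequence generates an admissible dissipative solution $(\rho,m,R',P')$, which satisfies \eqref{eq:D} by Theorem~\ref{Thm:main}. The tensor $D=R'+P'I-R-PI$ satisfies $\dv D=0$, and $D\geq0$ for $x\notin\overline{B_r}$.

Choose $h\in C^\infty(\T^d)$ with $D_x^2h=I$ on $\overline{B_r}$ and $D_x^2h\leq I$ everywhere. For example, let $\nabla_xh=\vartheta(|x|)x$ with a non-increasing cutoff $\vartheta$. Testing $\dv D=0$ with $\nabla_xh$ gives, for a.e.\ $t$,
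\begin{align*}
\int_{\T^d}\tr D=\int_{\T^d}D:(I-D_x^2h)\geq0.
\end{align*}
Put $X(t)=\int_{\T^d}\tr R'$ and $\Pi(t)=\int_{\T^d}(P'-\rho^\gamma)$. The last inequality says that $X+d\Pi\geq dB+O(\tau^2)$. Lemma~\ref{Lem:trace} gives $X\geq\Pi/(\gamma-1)$. Therefore
\begin{align*}
\frac X2+\frac\Pi{\gamma-1}=\frac3{2N}(X+d\Pi)+\frac{N-3}{2N}\left(X-\frac\Pi{\gamma-1}\right)\geq\frac{3d}{2N}B+O(\tau^2).
\end{align*}
So for a.e.\ $t\in(t_0,T)$ the total energy of $(\rho,m,R',P')$ is at least
\begin{align*}
\mathcal E^0(t)+\frac{3d}{2N}B(t)+O(\tau^2).
\end{align*}
The constants in $O(\tau^2)$ do not depend on $(R',P')$. If $\tau$ was chosen small enough, then by \eqref{eq:window} and the continuity of $\mathcal E^0$ this exceeds $E_0$ for all $t$ close to $T$. This contradicts admissibility.
\end{proof}

\end{document}
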